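\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ent}{Ent}
\let\le\leqslant
\let\ge\geqslant

\title{\MakeUppercase{Adjacency Labelling from Separators Alone}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every graph class with strongly sublinear separators has adjacency
labels of $\log_2 n+\Oh(\log\log n)$ bits, and induced-universal graphs with
$n(\log n)^{\Oh(1)}$ vertices and edges. This covers planar graphs, proper
minor-closed classes and classes with product structure, as well as classes of
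geometric intersection graphs in every dimension. No structure theorem is used.
We also determine how large the separators may be. Separators of size
$o(n/\log n)$ guarantee subgraph-universal graphs with $n^{1+o(1)}$ edges and,
for classes of bounded degeneracy, labels of $(1+o(1))\log_2 n$ bits. For every
$\varepsilon>0$, separators of size $1+\varepsilon n/\log n$ guarantee neither,
even for bounded degree. Finally, we show that clique-width or twin-width $k$ can
force labels of $\Omega(k\log n)$ bits, which answers a question of Bonnet,
Duron, Sylvester, Zamaraev, and Zhukovskii.
\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{$f(n)$-bit adjacency labelling scheme} for a graph class $\G$ is a
function of two binary strings, the \emph{adjacency test}, with the following
property. The vertices of each $n$-vertex graph in $\G$ can be labelled with
strings of length at most $f(n)$ so that the test, applied to the labels of two
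vertices, reports whether they are adjacent. A graph $U_n$ is
\emph{induced-universal} for $\G$ if it has an induced copy of each $n$-vertex
graph in $\G$. It is \emph{subgraph-universal} if the copies are not required to
be induced. Throughout, $\log$ has base $2$.

A \emph{balanced separator} of an $m$-vertex graph is a set of vertices whose
removal leaves components with at most $2m/3$ vertices each. A class $\G$
\emph{has $s(m)$-separators} if every subgraph with $m\ge2$ vertices of a graph
in $\G$ has a balanced separator of size at most $s(m)$. The separators are
\emph{strongly sublinear} if $s(m)=\Oh(m^{1-\varepsilon})$ for some
$\varepsilon>0$. Our main result is the following.

\begin{thm}\label{thm:main}
Every class with strongly sublinear separators has a
$(\log n+\Oh(\log\log n))$-bit adjacency labelling scheme. Moreover, it has
induced-universal graphs with $n(\log n)^{\Oh(1)}$ vertices and edges.
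\end{thm}

The term $\log n$ is needed just to make the labels distinct. A logarithmic
factor in the number of edges is needed already for trees~\cite{CG}.

\subsection{Previous Work}

Kannan, Naor, and Rudich~\cite{KNR} related labelling schemes to
induced-universal graphs and labelled planar graphs with $4\lceil\log n\rceil$
bits. The optimal leading term $\log n$ was then reached for one class after
another. Forests have labels of $\log n+\Oh(1)$ bits~\cite{ADK}. Gavoille and
Labourel~\cite{GL} obtained $\log n+\Oh(\log\log n)$ bits for bounded treewidth.
Following work of Bonamy, Gavoille, and Pilipczuk~\cite{BGP}, planar graphs were
handled by Dujmovi\'c, Esperet, Gavoille, Joret, Micek, and Morin~\cite{DEGJMM}.
Their labels have $\log n+\Oh(\sqrt{\log n\log\log n})$ bits. Their proof applies
to classes with \emph{product structure}, that is, to subgraphs of the strong
product of a bounded-treewidth graph and a path. For these classes the
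lower-order term was reduced to $\Oh(\sqrt{\log n})$ by Gawrychowski and
Janczewski~\cite{GJ}, and to $\Oh(\log\log n)$ by Rotbart~\cite{Rot}.

Recently, Dujmovi\'c, Gavoille, Joret, Micek, Morin, and Wood~\cite{DGJMMW1} used
the Graph Minor Structure Theorem to label every proper minor-closed class with
$\log n+\Oh((\log n)^{3/4})$ bits. Rotbart~\cite{Rot} reduced this lower-order
term to $\Oh(\sqrt{\log n\log\log n})$.

The number of edges has a parallel history. Babai, Chung, Erd\H{o}s, Graham, and
Spencer~\cite{BCEGS} used separators to build subgraph-universal graphs with
$\Oh(n^{3/2})$ edges for planar graphs. With $\Oh(m^{1-\varepsilon})$-separators,
$0<\varepsilon<1$, their method gives $\Oh(n^{2-\varepsilon})$ edges. Separators
were known to give much more when the maximum degree is
bounded~\cite{BCLR1,Cap}. Without a degree bound, near-linear constructions have
come from structure theorems. Induced-universal graphs with $n^{1+o(1)}$ vertices
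and edges were found by Esperet, Joret, and Morin~\cite{EJM} for classes with
product structure, and by Dujmovi\'c et al.~\cite{DGJMMW2} for proper
minor-closed classes. For planar graphs, the bound in~\cite{DGJMMW2} is
$n\cdot2^{\Oh(\sqrt{\log n})}$.

It is natural to look for one property that explains all these results. Several
papers, including~\cite{DEGJMM}, asked whether it suffices for a monotone class
to contain only $n!\,2^{\Oh(n)}$ labelled $n$-vertex graphs. Bonnet, Duron,
Sylvester, Zamaraev, and Zhukovskii~\cite{BDSZZ} showed that it does not.

\subsection{New Results}

Theorem~\ref{thm:main} shows that having small separators is such a property.
Proper minor-closed classes~\cite{AST} and classes with product structure have
$\Oh(\sqrt m)$-separators. The theorem therefore improves the label length
in~\cite{DGJMMW1,Rot} for minor-closed classes, and it improves the number of
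edges in~\cite{EJM,DGJMMW2} even for planar graphs. It also applies to
\begin{enumerate}[noitemsep]
\item intersection graphs of balls in a fixed dimension, with each point in a
bounded number of balls~\cite{MTTV};
\item string graphs with no $K_{s,s}$ subgraph~\cite{FP}; and, more generally,
\item graphs with no $K_{s,s}$ subgraph that exclude a fixed induced
minor~\cite{KL}.
\end{enumerate}
In dimension three, the first family can require separators of size
$\Omega(m^{2/3})$, so neither kind of structure theorem applies to it.

Much larger separators still give the optimal leading term. A class is
\emph{degenerate} if, for some $d$, all non-empty subgraphs of its members have
minimum degree at most $d$. It has \emph{expansion} $\nabla(r)$ if all depth-$r$
minors of its members (see Section~\ref{sec:shallow}) have edge-to-vertex ratio
at most $\nabla(r)$. The expansion is \emph{subexponential} if one can take a
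real-valued function $\nabla(r)=2^{o(r)}$.

\begin{thm}\label{thm:threshold}
Let $\G$ be a class that has $o(m/\log m)$-separators or has subexponential
expansion. Then $\G$ has subgraph-universal graphs with $n^{1+o(1)}$ vertices and
edges. If $\G$ is degenerate, then it has induced-universal graphs with
$n^{1+o(1)}$ vertices and edges, and a $(1+o(1))\log n$-bit adjacency labelling
scheme.
\end{thm}

Degeneracy is automatic for subexponential expansion, and for
$\Oh(m/(\log m)^{1+\varepsilon})$-separators~\cite{LRT}. Both growth conditions
in Theorem~\ref{thm:threshold} are best possible.

\begin{thm}\label{thm:sharp}
For every $\varepsilon>0$ there are $\delta>0$ and a class of graphs of maximum
degree at most $64$, with $(1+\varepsilon m/\log m)$-separators and expansion
$\Oh(2^{\varepsilon r})$, that satisfies the following for infinitely many $n$.
Every adjacency labelling scheme uses at least $(1+\delta)\log n$ bits, and every
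subgraph-universal graph has at least $n^{1+\delta}$ edges.
\end{thm}

Bounded clique-width and bounded twin-width~\cite{BGKTW} are the usual dense
generalizations of bounded treewidth and of excluding a minor. Bonnet et
al.~\cite[Question~2]{BDSZZ} asked whether there is an absolute constant $c$ such
that every class of either kind has labels of $(c+o(1))\log n$ bits. There is no
such constant.

\begin{thm}\label{thm:dense}
Let $k,L\ge1$ be integers and let $n=k2^L$. Every adjacency labelling scheme for
the graphs whose clique-width and twin-width are both at most $2k$ uses at least
$\frac k2\log(n/k)-1$ bits on some $n$-vertex graph.
\end{thm}

For clique-width, the known upper bound is $\Oh(k\log k\cdot\log n)$
bits~\cite{Spi}.

The idea behind the upper bounds is to give each vertex a binary \emph{name} so
that few vertices share a name and the names of adjacent vertices nearly agree.
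A vertex can then describe a neighbour by listing the disagreements. We generate
the names one bit at a time. In each round, a few heavy vertices stop receiving
bits, which leaves a graph whose balls of large radius are all light. We
partition this graph at random into light clusters and toss one coin for each
cluster.

Most vertices then receive the same bit as their neighbours, but a label bound
must hold for every vertex. So whenever a vertex sees a disagreement, we
multiply its weight by a large factor. This hardly changes the total weight, and
it makes that vertex stop earlier. The bits saved in its name pay for the list
of disagreements.

Nearly agreeing names are familiar from low-dilation embeddings of
bounded-degree graphs in hypercubes~\cite{BCLR2}. Weight-dependent code lengths
and short transition codes are both central to~\cite{DEGJMM}. Other borrowed
tools are credited where they appear.

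\subsection{Outline}

Section~\ref{sec:prelim} collects definitions and tools, including hub systems.
Section~\ref{sec:names} constructs the names. Section~\ref{sec:labels} turns
names into labels and universal graphs, which already settles the special case
of minor-closed classes. Section~\ref{sec:general} obtains hub systems from
separators and proves Theorems~\ref{thm:main} and~\ref{thm:threshold}.
Section~\ref{sec:lower} proves Theorems~\ref{thm:sharp} and~\ref{thm:dense}, and
Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $|G|:=|V(G)|$. The length of a path is its
number of edges and may be $0$. An \emph{$r$-ball} of a graph $F$ is the set of
vertices at distance at most $r$, in $F$, from some vertex. For a function $w$ on
vertices and a vertex set $S$, let $w(S):=\sum_{v\in S}w(v)$. The positions of a
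string $\sigma$ are numbered $0,\dots,|\sigma|-1$.

\subsection{Separators and Shallow Minors}\label{sec:shallow}

A \emph{depth-$r$ minor} of $G$ is a graph obtained from a subgraph of $G$ by
contracting disjoint connected subgraphs of radius at most $r$, called
\emph{branch sets}. Let $\omega_r(\G)$ be the supremum of all $h$ such that $K_h$
is a depth-$r$ minor of a graph in $\G$. The next lemma uses the expander
argument of Dvo\v r\'ak and Norin~\cite{DN1}.

\begin{lem}\label{lem:shallow}
If $\G$ has strongly sublinear separators, then $\omega_r(\G)$ is bounded by a
polynomial in $r$. If $\G$ has $o(m/\log m)$-separators or subexponential
expansion, then $\omega_r(\G)\le2^{o(r)}$.
\end{lem}

\begin{proof}
The claim about expansion follows from $\omega_r(\G)\le2\nabla(r)+1$.

For separators we use two published facts. A graph all of whose subgraphs have
balanced separators of size at most $a$ has treewidth $\Oh(a)$~\cite{DN2}. For
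every $h\ge2$ there is an $h$-vertex graph $F_h$ of maximum degree at most $3$
and treewidth $\Omega(h)$, because expanders have linear treewidth~\cite{GM}.

Let $\G$ have $s(m)$-separators, where we may assume that $s$ is non-decreasing.
Suppose that $K_h$ is a depth-$r$ minor of $G\in\G$. Keeping at most three paths
from the centre of each branch set gives a subgraph of $G$ with at most
$(3r+1)h$ vertices that has $F_h$ as a minor. Hence
$ch\le s((3r+1)h)$ for an absolute constant $c>0$.

If $s(m)=\Oh(m^{1-\varepsilon})$, this gives $h=\Oh((r+1)^{1/\varepsilon})$. If
$s(m)=o(m/\log m)$, then for each $\delta>0$ and all $h\ge h_0(\delta)$ it gives
$c\log h\le\delta(3r+1)$.
\end{proof}

\subsection{Hub Systems}

An \emph{$r$-hub system} of a graph $G$ assigns a set $H(v)\subseteq V(G)$ to each
vertex $v$, so that every path of length at most $r$, with ends $x$ and $y$ say,
contains a vertex of $H(x)\cap H(y)$. Its \emph{size} is $\max_v|H(v)|$.
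Enlarging the sets $H(v)$ preserves the defining property.

This is a variant of the 2-hop covers of Cohen, Halperin, Kaplan, and
Zwick~\cite{CHKZ}. Examples come from the weak colouring numbers of Kierstead and
Yang~\cite{KY}. Order $V(G)$ linearly, and let $H(v)$ consist of all $u$ such that
$u$ is the least vertex of some path of length at most $r$ from $v$ to $u$. This
is an $r$-hub system, as the least vertex of a short path belongs to the sets of
both ends. The \emph{weak $r$-colouring number} of $G$ is the least size obtained
in this way.

\subsection{Random Shifts}

We use the exponential shifts of Miller, Peng, and Xu~\cite{MPX}; see
also~\cite{MPVX}. Let $F$ be a graph with at most $n$ vertices, let $\lambda>0$,
and put $\tau:=3\lambda^{-1}\ln n$. Each vertex $c$ independently draws an
exponential random variable $\xi_c$ of rate $\lambda$. The \emph{score} of $c$ at
a vertex $v$ is $\min\{\xi_c,\tau\}-\dist_F(c,v)$. The \emph{leader} of $v$ is the
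vertex of highest score at $v$, with ties broken by a fixed order. For $s\ge0$, an
\emph{$s$-contender} at $v$ is a vertex whose score at $v$ is within $s$ of the
highest.

\begin{lem}\label{lem:shifts}
For every vertex $v$ of $F$ and every $s\ge0$:
\begin{enumerate}[label=(\roman*),noitemsep]
\item every $s$-contender at $v$ is at distance at most $\tau+s$ from $v$;
\item if $\dist_F(u,v)\le s/2$, then the leader of $u$ is an $s$-contender at $v$;
\item the expected number of $s$-contenders at $v$ is at most $e^{\lambda s}+1/n$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (i) holds because the score of $v$ at $v$ is non-negative. Item (ii) holds
because each score changes by at most $s/2$ between $u$ and $v$.

For (iii), first omit the truncation at $\tau$. Fix $c$ in the component of $v$,
and condition on all variables other than $\xi_c$. There is then some
$x\in[-\infty,\infty)$ such that $c$ has the strictly highest score exactly when
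$\xi_c>x$, and is an $s$-contender exactly when $\xi_c\ge x-s$. We have
$\Pr(\xi_c\ge x-s)\le e^{\lambda s}\Pr(\xi_c>x)$. Removing the conditioning and
summing over $c$ bounds the expectation by $e^{\lambda s}$. The truncation has an
effect with probability at most $ne^{-\lambda\tau}=n^{-2}$, so it adds at most
$1/n$.
\end{proof}

\subsection{A Tail Bound}

The following is a standard moment estimate for locally dependent sums.

\begin{lem}\label{lem:tail}
Let $S=\sum_{v\in V}X_v$ be a finite sum of non-negative random variables, each a
function of some members of one independent family. Suppose that, for each $v$,
there is a set $B_v\subseteq V$ containing $v$ such that
$\sum_{u\in B_v}X_u\le\beta$ always holds, and such that $X_u$ and $X_v$ use
disjoint sets of members whenever $u\notin B_v$. If $\E S\le\mu$, then for all
positive integers $t$ and $m$,
\[
  \Pr\bigl(S>(1+1/t)(\mu+m\beta)\bigr)\le2^{-m/t}.
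\]
\end{lem}

\begin{proof}
Fix $v_1,\dots,v_i\in V$ and let $Y:=X_{v_1}\cdots X_{v_i}$. The terms of $S$
indexed by $B_{v_1}\cup\dots\cup B_{v_i}$ sum to at most $i\beta$, and every other
term is independent of $Y$. So $\E(YS)\le(\mu+i\beta)\E Y$. Summing over
$v_1,\dots,v_i$ gives $\E S^{i+1}\le(\mu+i\beta)\E S^i$, and hence
$\E S^m\le(\mu+m\beta)^m$. Now apply Markov's inequality to $S^m$ and use
$(1+1/t)^t\ge2$.
\end{proof}

\section{Nearly Agreeing Names}\label{sec:names}

In this section and the next, $n$ is a power of $2$, and $b\ge1$ and $t$ are
integers with $15\le t\le\sqrt n/2$. For Theorem~\ref{thm:main} we will have
$t=\log n$, and $b$ will be polylogarithmic in $n$. Define
\begin{gather*}
 r:=40t^2\log n,\qquad L:=2\log n,\qquad g:=2\lceil\log(2b)\rceil,\\
 Q:=4t^3b^2\log(4n),\qquad M:=2t\,n^{1+18/t}.
\end{gather*}
The goal of this section is the following lemma.

\begin{lem}\label{lem:names}
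Let $G$ be a graph with at most $n$ vertices and an $r$-hub system $H$ of size at
most $b$. Each vertex $v$ can be given a binary string $\nu(v)$ of length at most
$L$, its \emph{name}, and a set $J(v)\subseteq\{0,\dots,L-1\}$, so that:
\begin{enumerate}[label=\textup{(N\arabic*)},noitemsep,leftmargin=*]
\item each string is the name of at most $Q$ vertices;
\item if $u\in H(v)$, then $|\nu(u)|\le|\nu(v)|+g$;
\item if $j\notin J(v)$, and the names on a path of length at most $2$ starting
at $v$ all have a bit in position $j$, then these bits are equal;
\item $2^{|\nu(v)|}\,t^{|J(v)|}\le M$.
\end{enumerate}
\end{lem}

\subsection{Spreading Weight to the Hubs}

For a non-negative function $w$ on $V(G)$, define
\[
 (Aw)(u):=\sum_{v\,:\,u\in H(v)}w(v)
 \qquad\text{and}\qquad
 \widehat w:=\sum_{i\ge0}(2b)^{-i}A^iw .
\]
The operator $A$ multiplies the total weight by at most $b$, so the series
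converges. The map $w\mapsto\widehat w$ is linear and monotone, and
\begin{equation}\label{eq:hat}
 \widehat w\ge w,\qquad
 \widehat w(V(G))\le2w(V(G)),\qquad
 A\widehat w=2b(\widehat w-w)\le2b\,\widehat w .
\end{equation}
Once the weight has been spread in this way, deleting the heavy vertices makes
every ball light.

\begin{lem}\label{lem:light}
Let $R>0$ and $V':=\{v:\widehat w(v)\le R\}$. Every $r$-ball $B$ of $G[V']$
satisfies $\widehat w(B)\le2b^2R$.
\end{lem}

\begin{proof}
Let $x$ be the centre of $B$. Each $y\in B$ is joined to $x$ by a path in $G[V']$
of length at most $r$, so $H(y)$ meets $H(x)\cap V'$. By~\eqref{eq:hat},
\[
 \widehat w(B)\le\sum_{u\in H(x)\cap V'}(A\widehat w)(u)\le b\cdot2bR.\qedhere
\]
\end{proof}

\subsection{The Rounds}

Let $\alpha:=\frac12(1+6/t)$ and $R_j:=n\alpha^j$. Since $t\ge15$, we have
$\alpha^2<1/2$. Initially all names and all sets $J(v)$ are empty, and
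$w_0(v):=1$ for every $v$. Round $j=0,1,2,\dots$ has three steps.
\begin{enumerate}
\item Let $W_j:=\widehat{w_j}$ and $V_j:=\{v:W_j(v)\le R_j\}$.
\item Append one bit to the name of each vertex of $V_j$. The bits are chosen in
Lemma~\ref{lem:round} below.
\item Call $v\in V_j$ \emph{split} if some vertex at distance at most $2$ from $v$
in $G[V_j]$ received a different bit from $v$. For each split vertex $v$, add $j$
to $J(v)$ and set $w_{j+1}(v):=t\,w_j(v)$. For all other vertices of $G$, set
$w_{j+1}(v):=w_j(v)$.
\end{enumerate}
Weights never decrease and the thresholds decrease, so
$V_0\supseteq V_1\supseteq\cdots$. Also $V_L=\emptyset$, since $R_L<1$. Thus
$|\nu(v)|$ is the least $j$ with $v\notin V_j$, and it is at most $L$.

For $\sigma\in\{0,1\}^j$, let $C_\sigma$ be the set of vertices whose name begins
with $\sigma$. This set is known at the start of round $j$. We maintain the
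invariant
\begin{equation}\label{eq:inv}
 W_j(C_\sigma)\le QR_j\qquad\text{for all }\sigma\in\{0,1\}^j .
\end{equation}
It holds for $j=0$, because $W_0(V(G))\le2n$.

\begin{lem}\label{lem:round}
If~\eqref{eq:inv} holds for $j$, then the bits of round $j$ can be chosen so that
it holds for $j+1$.
\end{lem}

\begin{proof}
Apply random shifts to $F:=G[V_j]$ with $\lambda:=1/(8t^2)$, so that
$\tau=24t^2\ln n$. Each vertex of $F$ also tosses an independent fair coin. Give
each vertex the bit shown by the coin of its leader.

By Lemma~\ref{lem:shifts}(ii), a split vertex has at least two $4$-contenders.
Every vertex has at least one, so Lemma~\ref{lem:shifts}(iii) gives
\[
 \Pr(v\text{ is split})\le e^{4\lambda}-1+\frac1n
 \le\frac{3}{4t^2}+\frac1{4t^2}=\frac1{t^2}.
\]
By Lemma~\ref{lem:shifts}(i) with $s=0$, the bit of $v$ and the event that $v$ is
split depend only on the shifts and coins within distance $\tau+2\le r/2$ of $v$
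in $F$.

Fix $\sigma\in\{0,1\}^j$ with $C_\sigma\ne\emptyset$, and fix $a\in\{0,1\}$. Let
$\kappa(v):=\widehat{\one_v}(C_\sigma)$, where $\one_v$ is the unit weight at $v$.
Then $0\le\kappa(v)\le2$ by~\eqref{eq:hat}, and
$\widehat w(C_\sigma)=\sum_v\kappa(v)w(v)$ for every $w$, by linearity. Since
$W_{j+1}\ge W_j$ and $C_{\sigma a}\subseteq C_\sigma\cap V_j$,
\[
 W_{j+1}(C_{\sigma a})\le W_j(C_{\sigma a})+(W_{j+1}-W_j)(C_\sigma)
 =\sum_{v\in V_j}X_v=:S,
\]
where
\[
 X_v:=W_j(v)\,\one[v\in C_{\sigma a}]
      +(t-1)\,\kappa(v)\,w_j(v)\,\one[v\text{ is split}].
\]
Each bit is uniform, so
\[
 \E S\le\Bigl(\frac12+\frac{t-1}{t^2}\Bigr)W_j(C_\sigma)
 \le\Bigl(\frac12+\frac1t\Bigr)QR_j=:\mu .
\]
We also have $0\le X_v\le2tW_j(v)$. Let $B_v$ be the $r$-ball of $F$ centred at
$v$. By Lemma~\ref{lem:light}, $\sum_{u\in B_v}X_u\le4tb^2R_j=:\beta$. If
$u\notin B_v$, then $X_u$ and $X_v$ use disjoint sets of shifts and coins.

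Apply Lemma~\ref{lem:tail} with $m:=t\log(4n)$, and note that $m\beta=QR_j/t$.
With probability at least $1-1/(4n)$,
\[
 S\le\Bigl(1+\frac1t\Bigr)\Bigl(\frac12+\frac2t\Bigr)QR_j\le\alpha QR_j=QR_{j+1}.
\]
There are at most $2n$ pairs $(\sigma,a)$ to consider, so some outcome works for
all of them.
\end{proof}

\subsection{Properties of the Names}

\begin{proof}[Proof of Lemma~\ref{lem:names}]
Run the rounds with the bits given by Lemma~\ref{lem:round}. Property (N3) is
immediate from the definition of a split vertex.

A vertex whose name is $\sigma\in\{0,1\}^i$ lies in $C_\sigma\setminus V_i$, so
its $W_i$-weight exceeds $R_i$. Now (N1) follows from~\eqref{eq:inv}.

Let $i:=|\nu(v)|$ and $u\in H(v)$. By~\eqref{eq:hat},
\[
 W_{i+g}(u)\ge W_i(u)\ge\frac{(AW_i)(u)}{2b}\ge\frac{W_i(v)}{2b}
 >\frac{R_i}{2b}\ge R_{i+g}.
\]
So $u\notin V_{i+g}$, which proves (N2).

Property (N4) is trivial if $i=0$. Otherwise $v\in V_{i-1}$, and so
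\[
 t^{|J(v)|}=w_i(v)\le t\,w_{i-1}(v)\le tR_{i-1}\le2tR_i .
\]
Therefore $2^it^{|J(v)|}\le2tn(1+6/t)^L\le M$.
\end{proof}

\section{Graphs with Small Hub Systems}\label{sec:labels}

Fix an integer $d\ge1$. Let $\mathcal F$ be a family of $d$-degenerate graphs,
each with at most $n$ vertices and with an $r$-hub system of size at most $b_0$.
Put $b:=b_0+d$.

\subsection{The Labels}

For each $G\in\mathcal F$, orient the edges so that every vertex has at most $d$
out-neighbours. Add the out-neighbours of each vertex $v$ to $H(v)$, and apply
Lemma~\ref{lem:names}. By (N1), we can choose distinct \emph{identifiers}
$\id(v):=(\nu(v),i_v)$ with $i_v\in\{1,\dots,Q\}$. The label of $v$ is the tuple
\[
 \ell_G(v):=\bigl(\id(v);\ \id(u_1),\dots,\id(u_d)\bigr),
\]
where $u_1,\dots,u_d$ lists the out-neighbours of $v$, padded with copies of $v$.
The first entry is the \emph{head} and the others form the \emph{tail}. We will
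see that few tuples occur, so that a tuple can be stored as its index in a list.

\subsection{Adjacency Testing}

Two distinct vertices of $G$ are adjacent exactly when the head of one label
occurs in the tail of the other.

Let $U$ be the graph whose vertices are the tuples $\ell_G(v)$, and whose edges
are the pairs $\ell_G(v)\ell_G(u)$ with $vu\in E(G)$, taken over all
$G\in\mathcal F$. For each $G$, the map $\ell_G$ is injective and sends edges to
edges. Every edge of $U$ passes the test above, whichever graph it came from. So
$\ell_G$ also sends non-edges to non-edges, and $U$ contains every member of
$\mathcal F$ as an induced subgraph.

\subsection{Counting Labels and Edges}

Call a pair $(\sigma,J)$ \emph{admissible} if $\sigma$ is a binary string of
length at most $L$, $J\subseteq\{0,\dots,L-1\}$, and $2^{|\sigma|}t^{|J|}\le M$.
By (N4), each pair $(\nu(v),J(v))$ is admissible. Given $J$ and $|\sigma|$, there
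are at most $Mt^{-|J|}$ admissible choices of $\sigma$. Hence, for every $c\ge1$,
\begin{equation}\label{eq:count}
 \sum_{(\sigma,J)\text{ admissible}}c^{|J|}
 \le(L+1)M(1+c/t)^L\le(L+1)M\,n^{3c/t}.
\end{equation}

A \emph{$J$-variant} of $\sigma$ is a string of length at most
$\min\{L,|\sigma|+g\}$ that agrees with $\sigma$ in all their common positions
outside $J$. At most $2^{|J|}K$ identifiers have a name that is a $J$-variant of
$\sigma$, where
\[
 K:=(L+1)\,2^g\,Q=(bt\log n)^{\Oh(1)} .
\]

Let $u$ be an out-neighbour of $v$. By (N2) and (N3), $\nu(u)$ is a
$J(v)$-variant of $\nu(v)$. So an admissible pair $(\sigma,J)=(\nu(v),J(v))$
accounts for at most $Q(2^{|J|}K)^d$ vertices of $U$.

Next, let $y$ be an out-neighbour of $u$, and suppose that $\nu(u)$ and $\nu(y)$
disagree in position $j$. If $j<|\nu(v)|$, then $j\in J(v)$ by (N3). Otherwise
$|\nu(v)|\le j<|\nu(v)|+g$ by (N2). So $\nu(y)$ is a $J'$-variant of $\nu(u)$,
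where
\[
 J':=J(v)\cup\{|\nu(v)|,\dots,|\nu(v)|+g-1\}.
\]
The edge $\ell_G(v)\ell_G(u)$ is determined by $\ell_G(v)$, the place of $\id(u)$
in its tail, and the tail of $\ell_G(u)$. So $(\sigma,J)$ accounts for at most
$dQ(2^{|J|+g}K)^{2d}$ edges of $U$. Applying~\eqref{eq:count} with $c=4^d$ proves
the first part of the following theorem.

\begin{thm}\label{thm:hubs}
Let $n$ be a power of $2$ and let $t$ be an integer with $15\le t\le\sqrt n/2$.
Consider the graphs with at most $n$ vertices that have a $(40t^2\log n)$-hub
system of size at most $b_0$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item For each $d$, the $d$-degenerate ones are induced subgraphs of one graph
with at most $n^{1+C_d/t}(b_0t\log n)^{C_d}$ vertices and edges, where $C_d$
depends only on $d$.
\item All of them are subgraphs of one graph with at most
$n^{1+C/t}(b_0t\log n)^{C}$ vertices and edges, where $C$ is an absolute constant.
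\end{enumerate}
\end{thm}

\begin{proof}
It remains to prove (ii). Apply Lemma~\ref{lem:names} with $b=b_0$ to each graph,
and choose identifiers as before. Take as vertices all identifiers that occur,
and as edges all pairs $\id(v)\id(u)$ that arise from an edge $vu$. If
$|\nu(u)|\le|\nu(v)|$, then $\nu(u)$ is a $J(v)$-variant of $\nu(v)$ by (N3). So
each admissible pair $(\sigma,J)$ accounts for at most $Q$ vertices and
$Q2^{|J|}K$ edges. Apply~\eqref{eq:count} with $c=2$.
\end{proof}

\begin{rem}
For fixed $h$, graphs with no $K_h$ minor have weak $r$-colouring number
$\Oh(r^{h-1})$~\cite{HOQRS}. So Theorem~\ref{thm:hubs} with $t=\log n$ already
gives induced-universal graphs with $n(\log n)^{\Oh(1)}$ vertices and edges for
every proper minor-closed class.
\end{rem}

\section{Graphs with Small Separators}\label{sec:general}

Strongly sublinear separators do not force the weak $r$-colouring numbers to be
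polynomial in $r$~\cite{GKRSS}. However, we can afford factors of $\log n$. In
this section we find hub systems whose size is polynomial in $r$ and $\log n$.
The parameters fixed in Section~\ref{sec:names} are no longer in force.

\subsection{Breaking Large Balls}

The \emph{$i$-subdivision} of a graph replaces each edge by a path with $i$
internal vertices. We need a weak form of a result of Alon, Krivelevich, and
Sudakov~\cite{AKS}, and include its proof by dependent random choice.

\begin{lem}\label{lem:drc}
Let $a\ge1$ be an integer and let $0<\eta\le1$. A graph with $N\ge2a^3/\eta^2$
vertices and average degree at least $\eta N$ contains the $1$-subdivision of
$K_a$.
\end{lem}

\begin{proof}
Call a pair of vertices \emph{poor} if it has fewer than $a^2$ common neighbours.
Choose a uniformly random vertex, and keep each of its neighbours independently
with probability $\eta/a^2$. In expectation we keep at least $\eta^2N/a^2$
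vertices, and at most $\binom N2(a^2/N)(\eta/a^2)^2\le\eta^2N/(2a^2)$ poor pairs.
Discard one vertex of each poor pair. For some outcome, at least
$\eta^2N/(2a^2)\ge a$ vertices remain. Take $a$ of them. Since
$a+\binom a2\le a^2$, we can greedily give each pair an unused common neighbour.
\end{proof}

The next lemma is a polynomial version of the neighbourhood separators of
Ne\v set\v ril and Ossona de Mendez~\cite{NO}. Its proof samples a minor from a
flow of small congestion. This follows Biswal, Lee, and Rao~\cite{BLR}, and
Korhonen and Lokshtanov~\cite{KL}.

\begin{lem}\label{lem:break}
Let $\rho,q,h\ge1$ be integers, and let $G$ be a graph that does not have $K_h$ as
a depth-$6\rho$ minor. There is a set $Z$ of at most
$2^{10}(2\rho+1)^2q^8h^{12}$ vertices such that every $\rho$-ball of $G-Z$ has at
most $|G|/q$ vertices.
\end{lem}

\begin{proof}
Let $m:=|G|$ and $N:=32q^4h^6$. Let $\mathcal D$ be the set of probability
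distributions on paths of $G$ of length at most $2\rho$, with ordered ends, in
which each ordered pair of vertices is the pair of ends with probability at most
$q^2/m^2$. This set is compact and convex.

Suppose that, for some $Z$, the graph $G-Z$ has a $\rho$-ball $B$ with $|B|>m/q$.
Choose two independent uniform vertices of $B$ and join them by a shortest path
in $G-Z$. This gives a member of $\mathcal D$ whose paths avoid $Z$. In
particular, if $\mathcal D$ is empty, then $Z=\emptyset$ proves the lemma.

For $\mu\in\mathcal D$, let $p_\mu(v)$ be the probability that the path contains
$v$. Then $\sum_vp_\mu(v)\le2\rho+1$. Choose $\mu\in\mathcal D$ to minimize
$\sum_vp_\mu(v)^2$, and let
\[
 Z:=\Bigl\{v:p_\mu(v)>\frac1{(2\rho+1)N^2}\Bigr\}.
\]
Then $|Z|\le(2\rho+1)^2N^2$, which is the stated bound. Suppose, for a
contradiction, that $G-Z$ has a $\rho$-ball with more than $m/q$ vertices. Then
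some $\mu'\in\mathcal D$ avoids $Z$. Moving from $\mu$ towards $\mu'$ cannot
decrease the sum of squares, so
\[
 \sum_vp_\mu(v)^2\le\sum_vp_\mu(v)p_{\mu'}(v)\le N^{-2}.
\]
Hence two independent paths drawn from $\mu$ intersect with probability at most
$N^{-2}$.

We now build a random graph $F$ on $\{1,\dots,N\}$. Choose independent uniform
vertices $x_1,\dots,x_N$ of $G$. Given these, and independently for all $i<j$,
make $ij$ an edge with probability
\[
 \frac{m^2}{q^2}\,\mu\bigl(\text{the ends are }(x_i,x_j)\bigr)\le1 .
\]
If $ij$ is an edge, draw a path $P_{ij}$ from $\mu$ conditioned on these ends.
Overall, $ij$ is an edge with probability $q^{-2}$, and given that it is an edge,
$P_{ij}$ has distribution $\mu$. The outcomes for two disjoint pairs are
independent.

A \emph{conflict} is a pair of edges of $F$ that have no common end and whose
paths intersect. The expected number of edges is $\binom N2q^{-2}$. The expected
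number of conflicts is at most
$\frac12\binom N2^2q^{-4}N^{-2}\le\frac12\binom N2q^{-2}$. Delete one edge from
each conflict. For some outcome, what remains has no conflicts and has average
degree at least $(N-1)/(2q^2)\ge N/(4q^2)$. By Lemma~\ref{lem:drc}, it contains
the $1$-subdivision of $K_{h^2}$. As $K_{h^2}$ contains the $1$-subdivision of
$K_h$, it also contains the $3$-subdivision of $K_h$.

For each branch vertex $i$ of this $3$-subdivision, let $A_i$ be the union of
$\{x_i\}$ and the paths of the edges of the subdivision incident with $i$. It has
radius at most $2\rho$ about $x_i$. For branch vertices $i<j$, let $B_{ij}$ be the
union of the paths of the two middle edges between $i$ and $j$. There are no
conflicts, so the graphs $A_i$ are pairwise disjoint, the graphs $B_{ij}$ are
pairwise disjoint, and $B_{ij}$ avoids $A_k$ for $k\notin\{i,j\}$. Also, $B_{ij}$
contains a path of length at most $4\rho$ from $A_i$ to $A_j$. Take a shortest
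such path and add its interior to $A_i$. Doing this for all $i<j$ gives branch
sets of radius at most $6\rho$ for $K_h$, a contradiction.
\end{proof}

\subsection{Finding Hubs}

We alternate between breaking the large balls and covering what is left by
slightly overlapping pieces. These are sparse covers in the sense of Awerbuch and
Peleg~\cite{AP}.

\begin{lem}\label{lem:findhubs}
Let $n\ge2$, $1\le k\le n$ and $r,h\ge1$ be integers. Let $G$ be a graph with at
most $n$ vertices that does not have $K_h$ as a depth-$48k^2r$ minor. Then $G$ has
an $r$-hub system of size $(2krh\,n^{1/k})^{\Oh(1)}$, where the implicit constant
is absolute.
\end{lem}

\begin{proof}
Let $q:=\lceil n^{1/k}\rceil$, $\rho:=8k^2r$, and
$z:=2^{10}(2\rho+1)^2q^8h^{12}$. We build a random rooted tree. Each node carries
a set $X\subseteq V(G)$ and a subset $Z_X\subseteq X$ of size at most $z$. The
root carries $V(G)$.

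At a node $X$ of depth less than $k$, obtain $Z_X$ by applying
Lemma~\ref{lem:break} to $G[X]$. Apply fresh random shifts to $F:=G[X]-Z_X$ with
$\lambda:=(\ln n)/(2k^2r)$, so that $\tau=6k^2r$. For each $c\in V(F)$, create a
child that carries
\[
 X_c:=\{v\in V(F):c\text{ is a $2r$-contender at }v\},
\]
unless this set is empty. By Lemma~\ref{lem:shifts}(i), $X_c$ lies in a
$\rho$-ball of $F$, so $|X_c|\le|X|/q$. A node $X$ of depth $k$ therefore has
$|X|\le1$. It gets no children, and we set $Z_X:=X$.

Let $H^*(v)$ be the union of the sets $Z_X$ over all nodes $X$ that contain $v$.
We claim that $H^*$ is an $r$-hub system for every outcome. Let $P$ be a path of
length at most $r$, and let $X$ be a deepest node containing $V(P)$. Suppose that
$P$ avoids $Z_X$. Then $X$ has depth less than $k$. By
Lemma~\ref{lem:shifts}(ii), $V(P)\subseteq X_c$, where $c$ is the leader of an end
of $P$. This contradicts the choice of $X$. So $P$ meets $Z_X$, and the claim
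follows.

Condition on a node that contains $v$. By Lemma~\ref{lem:shifts}(iii), the
expected number of its children that contain $v$ is at most $n^{1/k^2}+1/n$.
Summing over all depths gives
\[
 \E|H^*(v)|\le z(k+1)\bigl(n^{1/k^2}+1/n\bigr)^k\le3z(k+1)n^{1/k}.
\]
To get a bound for all vertices at once, define
\[
 H(v):=\{u:\Pr(u\in H^*(v))\ge1/(r+1)\}.
\]
Then $|H(v)|\le(r+1)\,\E|H^*(v)|$, which is within the stated bound. Let $P$ be a
path of length at most $r$ with ends $x$ and $y$. In every outcome, one of its at
most $r+1$ vertices lies in $H^*(x)\cap H^*(y)$. Some vertex of $P$ therefore does
so with probability at least $1/(r+1)$, and this vertex lies in $H(x)\cap H(y)$.
\end{proof}

\subsection{The Labels}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:threshold}]
It suffices to construct, for each large power of two $n$, a graph $U_n$ that is
universal for all members of $\G$ with at most $n$ vertices. In the induced case
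this also gives the labels. Indeed, round the number of vertices up to a power of
two $n$. Label a vertex by a prefix-free encoding of $\log n$, which takes
$\Oh(\log\log n)$ bits, followed by the index of its image in $V(U_n)$. The
adjacency test reads $n$ and looks up the two indices in $U_n$.

Given an integer $t$ with $15\le t\le\sqrt n/2$, set
\[
 k:=t,\qquad r:=40t^2\log n,\qquad h:=\omega_{48k^2r}(\G)+1 .
\]
By Lemma~\ref{lem:findhubs}, Theorem~\ref{thm:hubs} applies with
$b_0=(t\,h\,n^{1/t}\log n)^{\Oh(1)}$. It gives a subgraph-universal graph with at
most
\begin{equation}\label{eq:final}
 n^{1+C'/t}\,(t\,h\log n)^{C'}
\end{equation}
vertices and edges. If $\G$ is degenerate, it gives an induced-universal graph
satisfying the same bound. In both cases $C'$ is independent of $t$ and $n$.

Suppose that $\G$ has strongly sublinear separators. Then it is
degenerate~\cite{LRT}. Take $t:=\log n$. By Lemma~\ref{lem:shallow},
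$h=(\log n)^{\Oh(1)}$. So~\eqref{eq:final} is $n(\log n)^{\Oh(1)}$, which proves
Theorem~\ref{thm:main}.

Now let $\G$ be as in Theorem~\ref{thm:threshold}, and fix $t$. Then
$48k^2r=\Oh(\log n)$, so $h=n^{o(1)}$ by Lemma~\ref{lem:shallow}.
Hence~\eqref{eq:final} is $n^{1+C'/t+o(1)}$. Since $t$ can be arbitrarily large,
this proves Theorem~\ref{thm:threshold}.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Separators of Size $\varepsilon n/\log n$}

We count the lifts of a suitable subgraph of a hypercube. Moshkovitz and
Shapira~\cite{MS} used subgraphs of hypercubes to obtain graphs all of whose
subgraphs expand poorly. Alon et al.~\cite{ADJMNS} counted lifts to obtain lower
bounds for universal graphs. We need a certificate for small separators that
survives lifting.

Call a graph \emph{$R$-wide} if there is a map $\phi$ from its vertices to some
$\mathbb Z^D$ such that $\|\phi(u)-\phi(v)\|_1\le1$ for every edge $uv$, and every
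cycle contains vertices $u,v$ with $\|\phi(u)-\phi(v)\|_1>R$. Subgraphs of
$R$-wide graphs are $R$-wide.

\begin{lem}\label{lem:wide}
For $R\ge8$, every $R$-wide graph $F$ with $m$ vertices and maximum degree at most
$64$ has a balanced separator of size at most $1+264m/R$.
\end{lem}

\begin{proof}
Let $\gamma:=256/R$. A \emph{coordinate cut} of a set $S\subseteq V(F)$ divides it
according to whether $\phi_i(v)\le x$, for some coordinate $i$ and integer $x$.
Start with $S:=V(F)$. Suppose that $S$ has a coordinate cut $(S',S'')$ with
$0<|S'|\le|S''|$ that is crossed by at most $\gamma|S'|$ edges. Put one end of each
crossing edge into the separator, replace $S$ by $S''$, and repeat. This uses at
most $\gamma m$ vertices in total, and each set $S'$ has at most $m/2$ vertices.

When this stops, let $z\in\mathbb Z^D$ be a coordinatewise median of the points
$\phi(v)$, $v\in S$. Each edge crosses the cut of at most one pair $(i,x)$.
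Summing over all such pairs gives
\[
 \sum_{v\in S}\|\phi(v)-z\|_1=\sum_{i,x}\min\{|S'|,|S''|\}
 \le\frac{32m}{\gamma}=\frac{mR}8 .
\]
So at most $m/2$ vertices of $S$ are mapped to distance more than $R/4$ from $z$.
The interval $(R/4,R/2]$ contains at least $R/8$ integers. For one of them, say
$y$, at most $8m/R$ vertices of $S$ are mapped to distance exactly $y$ from $z$.
Add these to the separator. They separate the vertices of $S$ at distance more
than $y$, of which there are at most $m/2$, from those at distance less than $y$.
The latter induce a forest, since $F$ is $R$-wide. Deleting at most one more
vertex breaks this forest into components of size at most $m/2$.
\end{proof}

\begin{lem}\label{lem:base}
Let $R\ge1$ be an integer and let $D:=2^{12}R$. The hypercube $\{0,1\}^D$ has a
spanning subgraph $X$ with $3\cdot2^D$ edges and maximum degree at most $64$, in
which every cycle contains two vertices at Hamming distance more than $R$.
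\end{lem}

\begin{proof}
Select each edge independently with probability $16/D$. In expectation,
$8\cdot2^D$ edges are selected. Call a selected edge \emph{good} if it meets at
most $63$ other selected edges. A selected edge meets fewer than $32$ others in
expectation, so it is good with probability at least $1/2$. Thus the expected
number of good edges is at least $4\cdot2^D$, and they form a graph of maximum
degree at most $64$.

Call a cycle \emph{narrow} if all Hamming distances on it are at most $R$. Traverse
a narrow cycle of length $i$ from a vertex $x$. Exactly $i/2$ steps move away from
$x$, each in at most $D$ ways. The other $i/2$ steps move towards $x$, each in at
most $R$ ways. So the hypercube has at most $2^D2^i(RD)^{i/2}=2^D(D/32)^i$ narrow
cycles of length $i$. The expected number of selected narrow cycles is at most
$2^D\sum_{i\ge4}2^{-i}<2^D$. Delete one edge from each. For some outcome at least
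$3\cdot2^D$ good edges remain, and we keep exactly that many.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix an integer $a\ge2^{22}/\varepsilon$. For large $R$, take $D$ and $X$ from
Lemma~\ref{lem:base}, and put $f:=2^D$. A \emph{lift} of $X$ has vertex set
$V(X)\times\{1,\dots,f\}$. For each edge $xy$ of $X$, it has a perfect matching
between $\{x\}\times\{1,\dots,f\}$ and $\{y\}\times\{1,\dots,f\}$. Replace each edge
of a lift by a path of length $a$. The resulting graph has $n:=(3a-2)f^2$ vertices
and $n':=3af^2$ edges, where $n\le n'\le3n$. Its maximum degree is at most $64$.
Let $\G$ consist of these graphs, for all sufficiently large $R$, and their
subgraphs.

Map $(x,i)$ to $ax\in\mathbb Z^D$, and map the subdivision vertices to the lattice
points in between. A cycle of a lift projects to a closed walk in $X$ that never
immediately reverses an edge. The edges of such a walk contain a cycle of $X$. So
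each subdivided lift is $aR$-wide. Its subgraphs have $m\le n\le2^{3D}$ vertices,
so Lemma~\ref{lem:wide} gives them balanced separators of size at most
\[
 1+\frac{264\cdot2^{12}\,m}{aD}\le1+\frac{2^{22}\,m}{a\log m}
 \le1+\frac{\varepsilon m}{\log m}.
\]
For our fixed $a$, each $(r+1)$-ball has $\Oh(64^{r/a})=\Oh(2^{\varepsilon r})$
vertices. This bounds the maximum degree of every depth-$r$ minor, and hence the
expansion.

There are $(f!)^{3f}\ge(f/e)^{3f^2}$ lifts. At most $(f^2)!\le f^{2f^2}$ of them are
isomorphic to a given graph. A subdivided lift determines the lift up to
isomorphism once its original vertices are marked, and there are at most $2^n$
markings. So, for large $R$, the number of non-isomorphic subdivided lifts is at
least
\[
 (f/e^3)^{f^2}\,2^{-n}\ge n^{n/(7a)} .
\]
Suppose that a labelling scheme uses $T$ different labels on these graphs. The
multiset of labels determines the graph, so
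$(e(T+n)/n)^n\ge\binom{T+n}n\ge n^{n/(7a)}$. Suppose instead that a
subgraph-universal graph has $T$ edges. Then
$(eT/n)^{3n}\ge\binom T{n'}\ge n^{n/(7a)}$. In both cases
$T=\Omega(n^{1+1/(21a)})$, and the theorem follows with $\delta:=1/(22a)$.
\end{proof}

\subsection{Clique-Width and Twin-Width}

The next proof is an entropy version of the doubling argument that Gavoille,
Peleg, P\'erennes, and Raz~\cite{GPPR} used for distance labels in trees.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
For each binary string $\pi$ of length less than $L$, choose an independent uniform
matrix $M_\pi\in\{0,1\}^{k\times k}$. Define $G$ on
$\{0,1\}^L\times\{1,\dots,k\}$ as follows. If $x$ begins with $\pi0$ and $y$ begins
with $\pi1$, then $(x,a)$ and $(y,a')$ are adjacent exactly when $M_\pi[a,a']=1$.
There are no other edges.

Let $V_{\pi,a}$ be the set of vertices $(x,a)$ such that $x$ begins with $\pi$. We
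can build $G$ from the bottom up with $2k$ colours. At $\pi$, give $V_{\pi0,a}$ the
colour $a$ and $V_{\pi1,a}$ the colour $k+a$, join colour classes as $M_\pi$
prescribes, and then recolour $k+a$ to $a$. So $G$ has clique-width at most $2k$.
Similarly, contract $V_{\pi0,a}$ with $V_{\pi1,a}$ for $a=1,\dots,k$, taking the
strings $\pi$ in order of decreasing length. Parts below incomparable strings are
complete or anticomplete to each other. Each part is thus mixed to fewer than
$2k$ others, so $G$ has twin-width at most $2k$.

Fix a labelling of each possible $G$, with labels of length at most $f$. For
$0\le i\le L$ and $\sigma\in\{0,1\}^{L-i}$, let $S_\sigma$ be the ordered list of
labels of the vertices $(x,a)$ such that $x$ \emph{ends} with $\sigma$. Writing
$\Ent$ for Shannon entropy, let
\[
 E_i:=\sum_{\sigma\in\{0,1\}^{L-i}}\Ent(S_\sigma).
\]
Let $Z_i:=(M_\pi:|\pi|<i)$, so that $\Ent(Z_i)=k^2(2^i-1)$. The first $i$ bits of the
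strings $x$ that end with $\sigma$ take all values. So the adjacency test recovers
$Z_i$ from $S_\sigma$.

Now let $i<L$ and $|\sigma|=L-i-1$. The list $S_\sigma$ is made up of $S_{0\sigma}$
and $S_{1\sigma}$, and each of these determines $Z_i$. By subadditivity of entropy
conditioned on $Z_i$,
\[
 \Ent(S_\sigma)\le\Ent(S_{0\sigma})+\Ent(S_{1\sigma})-\Ent(Z_i).
\]
Hence $E_i-E_{i+1}\ge2^{L-i-1}k^2(2^i-1)$. Also $E_L\ge k^2(2^L-1)$. Adding these
inequalities gives $E_0\ge k^2L2^{L-1}$. There are fewer than $2^{f+1}$ possible
labels, so $E_0\le2^Lk(f+1)$. Therefore $f\ge kL/2-1$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Near-linear universal graphs exist for every class with separators of size
$o(n/\log n)$, and this bound on the separators cannot be relaxed. Our proofs are
existence proofs. In contrast to~\cite{DEGJMM,GJ,Rot}, we make no claim about the
time needed to compute the labels or to test adjacency. Three further questions
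remain.
\begin{enumerate}
\item Does every class with strongly sublinear separators have labels of
$\log n+\Oh(1)$ bits?
\item Is degeneracy needed for the labelling scheme in
Theorem~\ref{thm:threshold}? It is used only to keep the tail of each label short.
\item The graphs in Theorem~\ref{thm:dense} are dense. Does every class of bounded
degree and bounded twin-width have labels of $(1+o(1))\log n$ bits?
\end{enumerate}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}

\bibitem{ADJMNS} N. Alon, N. Dodson, C. Jackson, R. McCarty, R. Nenadov, and
L. Southern. Universality for graphs with bounded density. Preprint, 2023.

\bibitem{AKS} N. Alon, M. Krivelevich, and B. Sudakov. Tur\'an numbers of
bipartite graphs and related Ramsey-type questions. \emph{Combin. Probab.
Comput.} 12, 2003.

\bibitem{AST} N. Alon, P. Seymour, and R. Thomas. A separator theorem for
nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.

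\bibitem{ADK} S. Alstrup, S. Dahlgaard, and M. B. T. Knudsen. Optimal induced
universal graphs and adjacency labeling for trees. \emph{J. ACM} 64, 2017.

\bibitem{AP} B. Awerbuch and D. Peleg. Sparse partitions. \emph{FOCS}, 1990.

\bibitem{BCEGS} L. Babai, F. R. K. Chung, P. Erd\H{o}s, R. L. Graham, and
J. H. Spencer. On graphs which contain all sparse graphs. In \emph{Theory and
Practice of Combinatorics}, 1982.

\bibitem{BCLR1} S. N. Bhatt, F. R. K. Chung, F. T. Leighton, and
A. L. Rosenberg. Universal graphs for bounded-degree trees and planar graphs.
\emph{SIAM J. Discrete Math.} 2, 1989.

\bibitem{BCLR2} S. N. Bhatt, F. R. K. Chung, F. T. Leighton, and
A. L. Rosenberg. Efficient embeddings of trees in hypercubes. \emph{SIAM J.
Comput.} 21, 1992.

\bibitem{BLR} P. Biswal, J. R. Lee, and S. Rao. Eigenvalue bounds, spectral
partitioning, and metrical deformations via flows. \emph{J. ACM} 57, 2010.

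\bibitem{BGP} M. Bonamy, C. Gavoille, and M. Pilipczuk. Shorter labeling schemes
for planar graphs. \emph{SIAM J. Discrete Math.} 36, 2022.

\bibitem{BDSZZ} \'E. Bonnet, J. Duron, J. Sylvester, V. Zamaraev, and
M. Zhukovskii. Small but unwieldy: a lower bound on adjacency labels for small
classes. \emph{SODA}, 2024. arXiv:2307.11225.

\bibitem{BGKTW} \'E. Bonnet, C. Geniet, E. J. Kim, S. Thomass\'e, and
R. Watrigant. Twin-width II: small classes. \emph{Comb. Theory} 2, 2022.

\bibitem{Cap} M. Capalbo. Small universal graphs for bounded-degree planar
graphs. \emph{Combinatorica} 22, 2002.

\bibitem{CG} F. R. K. Chung and R. L. Graham. On universal graphs for spanning
trees. \emph{J. London Math. Soc.} 27, 1983.

\bibitem{CHKZ} E. Cohen, E. Halperin, H. Kaplan, and U. Zwick. Reachability and
distance queries via 2-hop labels. \emph{SIAM J. Comput.} 32, 2003.

\bibitem{DEGJMM} V. Dujmovi\'c, L. Esperet, C. Gavoille, G. Joret, P. Micek, and
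P. Morin. Adjacency labelling for planar graphs (and beyond). \emph{J. ACM} 68,
2021. arXiv:2003.04280.

\bibitem{DGJMMW1} V. Dujmovi\'c, C. Gavoille, G. Joret, P. Micek, P. Morin, and
D. R. Wood. Adjacency labelling for proper minor-closed graph classes.
arXiv:2605.06616, 2026.

\bibitem{DGJMMW2} V. Dujmovi\'c, C. Gavoille, G. Joret, P. Micek, P. Morin, and
D. R. Wood. You can have it all: small sparse induced-universal graphs for
minor-closed classes. arXiv:2611.14194, 2026.

\bibitem{DN1} Z. Dvo\v r\'ak and S. Norin. Strongly sublinear separators and
polynomial expansion. \emph{SIAM J. Discrete Math.} 30, 2016.

\bibitem{DN2} Z. Dvo\v r\'ak and S. Norin. Treewidth of graphs with balanced
separations. \emph{J. Combin. Theory Ser. B} 137, 2019.

\bibitem{EJM} L. Esperet, G. Joret, and P. Morin. Sparse universal graphs for
planarity. \emph{J. London Math. Soc.} 108, 2023.

\bibitem{FP} J. Fox and J. Pach. A separator theorem for string graphs and its
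applications. \emph{Combin. Probab. Comput.} 19, 2010.

\bibitem{GL} C. Gavoille and A. Labourel. Shorter implicit representation for
planar graphs and bounded treewidth graphs. \emph{ESA}, 2007.

\bibitem{GPPR} C. Gavoille, D. Peleg, S. P\'erennes, and R. Raz. Distance
labeling in graphs. \emph{J. Algorithms} 53, 2004.

\bibitem{GJ} P. Gawrychowski and W. Janczewski. Simpler adjacency labeling for
planar graphs with B-trees. \emph{SOSA}, 2022.

\bibitem{GKRSS} M. Grohe, S. Kreutzer, R. Rabinovich, S. Siebertz, and
K. Stavropoulos. Coloring and covering nowhere dense graphs. \emph{SIAM J.
Discrete Math.} 32, 2018.

\bibitem{GM} M. Grohe and D. Marx. On tree width, bramble size, and expansion.
\emph{J. Combin. Theory Ser. B} 99, 2009.

\bibitem{HOQRS} J. van den Heuvel, P. Ossona de Mendez, D. Quiroz,
R. Rabinovich, and S. Siebertz. On the generalised colouring numbers of graphs
that exclude a fixed minor. \emph{European J. Combin.} 66, 2017.

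\bibitem{KNR} S. Kannan, M. Naor, and S. Rudich. Implicit representation of
graphs. \emph{SIAM J. Discrete Math.} 5, 1992.

\bibitem{KY} H. A. Kierstead and D. Yang. Orderings on graphs and game coloring
number. \emph{Order} 20, 2003.

\bibitem{KL} T. Korhonen and D. Lokshtanov. Induced-minor-free graphs:
separators, subexponential algorithms, and improved hardness results.
\emph{SODA}, 2024.

\bibitem{LRT} R. J. Lipton, D. J. Rose, and R. E. Tarjan. Generalized nested
dissection. \emph{SIAM J. Numer. Anal.} 16, 1979.

\bibitem{MPVX} G. L. Miller, R. Peng, A. Vladu, and S. C. Xu. Improved parallel
algorithms for spanners and hopsets. \emph{SPAA}, 2015.

\bibitem{MPX} G. L. Miller, R. Peng, and S. C. Xu. Parallel graph decompositions
using random shifts. \emph{SPAA}, 2013.

\bibitem{MTTV} G. L. Miller, S.-H. Teng, W. Thurston, and S. A. Vavasis.
Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM} 44,
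1997.

\bibitem{MS} G. Moshkovitz and A. Shapira. Decomposing a graph into expanding
subgraphs. \emph{Random Structures Algorithms} 52, 2018.

\bibitem{NO} J. Ne\v set\v ril and P. Ossona de Mendez. Structural sparsity.
\emph{Russian Math. Surveys} 71, 2016.

\bibitem{Rot} N. Rotbart. Tight B-trees for adjacency labeling.
arXiv:2611.11444, 2026.

\bibitem{Spi} J. P. Spinrad. \emph{Efficient Graph Representations}. American
Mathematical Society, 2003.

\end{thebibliography}
\end{document}
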